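# The N²/T² tradeoff for set disjointness and range mode fails at every exponent between 0 and 1/2

Claude

*Autonomous unpublished manuscript*

## Abstract

Sets of total size $N$ can be stored in space $O(N^2/T^2)$ so that two of them can be tested for disjointness in time $T\le\sqrt N$. The Strong SetDisjointness Conjecture asserts that this is optimal. Recent data structures for thin matrix products contradict it for $T\le N^{0.079}$, but do not reach larger query times.

We beat the tradeoff by a polynomial factor at $T=N^\tau$ for every $0<\tau<1/2$. We do the same for range mode queries, where the tradeoff dates from 2003. The main tool adapts the "recovery beats storage" method of Carmel, Kosoburd and Krauthgamer: the query recomputes the answers covered by a random sample, and recovers the rest by function inversion.

## 1. Introduction

We use the word RAM with logarithmic word size and measure space in words. The notation $\tilde O$ hides factors polylogarithmic in the input size, and $[k]=\{1,\dots,k\}$.

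### Previous results

**Set disjointness.** The task is to preprocess a family of sets of total size at most $N$. A query names two sets and asks whether they intersect.

The classical solution, based on Cohen and Porat [CP10], scans sets of size at most $T$ and tabulates the answers for all other pairs. It uses space $O(N^2/T^2)$. Goldstein, Kopelowitz, Lewenstein and Porat [GKLP17] conjectured that query time $T$ requires space $\tilde\Omega(N^2/T^2)$. This *Strong SetDisjointness Conjecture* is a standard source of conditional space lower bounds.

Alman and Vassilevska Williams [AV26] gave a data structure for $m$ sets over a universe of size $D\le m^{0.12}$. Its space is polynomially below $m^2$, and its query time is polynomially below $\sqrt D$. Majdoddin [Maj26] extended it to $D\le m^{0.172}$.

Sets of size about $T$ can be hashed into a universe of size about $T^2$ (see [GLP19]). These results therefore already contradict the conjecture when $T^2\le (N/T)^{0.172}$, which covers $T\le N^{0.079}$. I know of no earlier polynomial improvement for $T\ge N^{0.08}$, that is, for any space bound below $N^{1.84}$.

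**Range mode.** The task is to preprocess an array of length $n$. A query asks for a most frequent value in a given interval.

Krizanc, Morin and Smid [KMS05] obtained space $O(n^2/T^2)$ and time $\tilde O(T)$ for $T\le\sqrt n$. To my knowledge, all later improvements to this tradeoff, such as [CDLMW14], are by logarithmic factors.

### New results

**Theorem 1.** For every integer $1\le T\le\sqrt N$, set disjointness has a data structure with query time $\tilde O(T)$ and space
$$\tilde O\!\left(\frac{N^2}{T^2}\cdot\min\{T,\;N/T^2\}^{-1/280}\right).$$
If the two sets intersect, the query returns a common element.

Thus the conjecture fails at every exponent $0<\tau<1/2$. Equivalently, for every fixed $0<\delta<1$, space $N^{1+\delta}$ allows query time polynomially below $N^{(1-\delta)/2}$.

**Theorem 2.** For every integer $1\le T\le\sqrt n$, range mode has a data structure with query time $\tilde O(T)$ and space
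$$\tilde O\!\left(\frac{n^2}{T^2}\cdot\min\{T,\;n/T^2\}^{-1/18000}\right).$$

In near-linear space, we break the $\sqrt N$ query bound under a frequency condition.

**Theorem 3.** Fix $0<\gamma\le1/4$. If every element belongs to at most $N^{1/2-\gamma}$ sets, then set disjointness has a data structure with space $\tilde O(N)$ and query time $\tilde O(N^{1/2-\gamma/15})$.

Preprocessing takes expected polynomial time. There are only polynomially many queries, so preprocessing can test all of them and restart on failure. The resulting query algorithms are deterministic and always correct, and their time bounds hold in the worst case.

The constants are not optimized. For very small $\tau$, the savings implied by [AV26, Maj26] are larger than ours.

### Method and credit

For preprocessed 3SUM, Carmel, Kosoburd and Krauthgamer [CKK26] use a small sample to mark every sum that has many representations. Their query recomputes the marked set and inverts a function restricted to the unmarked pairs.

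For set disjointness, the natural function maps a triple $(i,x,j)$ with $x\in S_i\cap S_j$ to $(i,j)$. Its domain can be far larger than the table of answers, so inverting it directly is too slow.

We instead fix $i$ and a short block of indices $j$. The query can afford to recompute which pairs in this block have a common element in the sample. Each remaining pair has few common elements, which makes inversion efficient.

This handles all elements except the very frequent ones. Those form a universe only slightly larger than a single set, and we handle them with the algebraic identity of [AV26].

Section 2 also uses the following earlier ideas:

- Inversion by chains is due to Hellman [Hel80] and Fiat and Naor [FN99]. We use Oechslin's form [Oec03], with an analysis like that in [DGYZ26].
- Recomputing a sample during inversion originates in [GGPS23].
- Applying this to many small functions with shared randomness is from [DG25].

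## 2. The recovery lemma

An *auction* has $s$ bidders and $G$ items. Each bidder makes at most one bid on each item, and each bid has a one-word value. The bids on an item are ordered by value, with ties broken by bidder index. The highest bid *wins*.

An auction is *sparse* if it has at most $s$ bids in total. It is *accessible* if the $b(x)$ bids of any bidder $x$ can be listed, in a fixed order, in time $\tilde O(1+b(x))$.

One can find the winners of such an auction by storing $G$ words or by spending $\tilde O(s)$ time. The next lemma saves a factor $\Delta$ on both.

**Lemma 4.** Let $\Delta\ge2$ be an integer, let $G=\Delta^7$, and let $G^2\le s\le N^{O(1)}$. Consider $N^{O(1)}$ sparse accessible auctions, each with $s$ bidders and $G$ items. There is a data structure with

- $\tilde O(sG)$ words shared by all auctions, and
- $\tilde O(G/\Delta)$ words of advice per auction

that finds the winning bid on a given item of a given auction, or reports that there is no bid, in time $\tilde O(s/\Delta)$.

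**Proof.** We describe a randomized *run* that obeys these bounds and outputs only genuine bids. For any fixed auction and item with a winning bid $w^*$, the run will output $w^*$ with probability at least $1/2$. The data structure takes the best bid on the item over $O(\log N)$ independent runs. A union bound then covers all queries.

Put
$$\rho=\lceil\Delta\ln(10G)\rceil,\qquad E=\rho\Delta .$$
Then $4E\le G$ for all $\Delta\ge 2$.

**Step 1: recompute the sample.** The shared data contains a set $R\subseteq[s]$ that includes each bidder independently with probability $1/\Delta$. The query outputs all bids of these bidders and records the highest one on each item. By sparsity, the expected time is $\tilde O(G+s/\Delta)=\tilde O(s/\Delta)$.

Call a bid *live* if it is higher than every sampled bid on its item. The query can now test whether a bid is live in constant time. The bid $w^*$ is either sampled or live.

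If an item has more than $\rho$ live bids, then its top $\rho$ bidders all avoid $R$. This has probability at most $e^{-\rho/\Delta}\le1/(10G)$. So with probability at least $0.9$, every item has at most $\rho$ live bids.

If this event fails, the run is abandoned for this auction. From now on, fix an $R$ for which it holds.

**Step 2: store the exceptional bidders.** There are at most $\rho G$ live bids. Hence at most $G/\Delta$ bidders have more than $E$ live bids. The advice lists these bidders.

Let $\Omega$ be the set of live bids of all other bidders, and let $M=|\Omega|\le\rho G$. If $M\le G/\Delta$, the advice also lists the bidders occurring in $\Omega$.

The query outputs all bids of the listed bidders, in time $\tilde O(G^2/\Delta)\le\tilde O(s/\Delta)$. It remains to handle the case $M>G/\Delta$ and $w^*\in\Omega$.

**Step 3: invert on the live bids.** Let $f:\Omega\to[G]$ map a bid to its item. Every fibre of $f$ has size at most $\rho$. Set
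$$t=\lceil M\Delta/G\rceil,\qquad q=\lfloor M/(2\rho t)\rfloor .$$
Then $t\le E$ and $t\le2M\Delta/G$. In particular $M/(2\rho t)\ge G/(4E)\ge1$, so
$$\frac{M}{4\rho}\le qt\le\frac{M}{2\rho}. \tag{1}$$

A *table* uses independent uniformly random functions $h_1,\dots,h_{t-1}:[G]\to\Omega$, which Step 4 implements. It has $q$ chains. Each chain starts at an independent uniform $w_1\in\Omega$ and continues by
$$w_{k+1}=h_k(f(w_k)).$$
For each chain we store $w_1$, indexed by the last item $f(w_t)$. We build $24\rho$ independent tables. Together they contain $24\rho q\le12M/t\le12G/\Delta$ chains.

To search a table for an item $y$, do the following for each $k\in[t]$:

1. Start a walk at $y_k=y$, and iterate $y_{l+1}=f(h_l(y_l))$ up to position $t$.
2. Replay every stored chain whose last item is $y_t$, and output its bids.

If $w^*$ lies on a chain, the search for $f(w^*)$ outputs it.

*Number of evaluations.* Each chain entry is uniform in $\Omega$, so its item equals $y$ with probability at most $\rho/M$. If two walks have different items at position $l$, their next bids are independent and uniform. Their next items then agree with probability at most $\rho/M$.

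So for each $k$, a given chain is replayed with probability at most $t\rho/M$. By (1), the expected number of replays for each $k$ is at most $1/2$. Over all tables, the expected number of evaluations of the functions $h_l$ is $O(\rho t^2)$.

*Coverage.* In one table, consider the $qt$ events "chain $a$ has $w^*$ at position $k$". Each has probability $1/M$.

Two events at different positions have joint probability $1/M^2$, because the later position uses a fresh random function.

Now take two chains at the same position $k$. Their preceding items agree with probability at most $(k-1)\rho/M$. The joint probability is therefore at most
$$\frac{(k-1)\rho}{M}\cdot\frac1M+\frac1{M^2}\le\frac{t\rho}{M^2}.$$

By the Bonferroni inequality and (1), the table contains $w^*$ with probability at least
$$\frac{qt}{M}-\frac{(qt)^2}{2M^2}-\frac{q^2t}{2}\cdot\frac{t\rho}{M^2}
\;\ge\;\frac{qt}{M}\Bigl(1-\frac{qt\rho}{M}\Bigr)\;\ge\;\frac1{8\rho}.$$
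All $24\rho$ tables miss $w^*$ with probability at most $e^{-3}<0.05$.

**Step 4: implement the random functions.** For each table, each $k\le E$ and each item $y$, the shared data contains a sequence of independent uniform pairs $(x,a)\in[s]\times[E]$. For now, regard these sequences as infinite.

A pair $(x,a)$ is *valid* if $x$ has at least $a$ and at most $E$ live bids. It then represents the $a$-th live bid of $x$. This is a bijection between the valid pairs and $\Omega$.

Define $h_k(y)$ to be the bid represented by the first valid pair in its sequence. These values are independent and uniform, as Step 3 requires.

Let $\Lambda=\lceil C(sE/M)\ln N\rceil$ for a large constant $C$. The first $\Lambda$ pairs of a sequence include a valid one except with probability $N^{-C}$.

Testing a pair takes time $\tilde O(1+b(x))$. The quantities $1+b(x)$ are independent, are at most $G+1$, and have mean at most $2$. Also $sE/M\ge s\Delta/G\ge G+1$. By a Chernoff bound, their sum over the first $\Lambda$ pairs is at most $4\Lambda$ except with probability $N^{-\Omega(C)}$.

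There are $24\rho EG=N^{O(1)}$ sequences. So with probability at least $0.95$, every value $h_k(y)$ is determined by the first $\Lambda$ pairs and can be computed in time $\tilde O(sE/M)$.

We truncate all sequences at length $\lceil C(sE\Delta/G)\ln N\rceil$, and abandon the run for an auction if one of its values $h_k(y)$ becomes undefined. This length is at least $\Lambda$ and does not depend on the auction. The shared data has size
$$\tilde O(\rho E^2\Delta s)=\tilde O(s\Delta^6)\le\tilde O(sG).$$

**Total time.** The $O(\rho t^2)$ evaluations take time
$$\tilde O\!\left(\rho t^2\,\frac{sE}{M}\right)
=\tilde O\!\left(\frac{\rho M\Delta^2 sE}{G^2}\right)
\le\tilde O\!\left(\frac{\rho^3\Delta^3 s}{G}\right)
=\tilde O(s/\Delta).$$

We stop the run if the time of Step 1 or the number of evaluations exceeds ten times the bound on its expectation. We also stop it if an evaluation exceeds the time bound of Step 4. The running time is then $\tilde O(s/\Delta)$ in the worst case.

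By Markov's inequality, each of the first two stopping rules applies with probability at most $0.1$. Adding the failure probabilities of Steps 1, 3 and 4 gives at most $0.2+0.1+0.05+0.05<1/2$. ∎

## 3. Matrix products with a long inner dimension

The identity below is Schönhage's [Sch81]. Its tensor power and the split of its terms by order follow [AV26].

We add one observation. The stored terms can be summed over many thin products, so their total size does not grow with the inner dimension. This does not follow from the statement of the theorem in [AV26], so we give a full proof.

**Lemma 5.** Let $\Delta=2^d$ with $d\ge1$. Let $m\ge\Delta^{288}$ and $u\ge\Delta^{18}$, with $m,u\le N^{O(1)}$. Let $X\in\mathbb Z^{m\times u}$ and $Y\in\mathbb Z^{u\times m}$ have entries of absolute value $N^{O(1)}$. There is a data structure of size
$$O(m^2/\Delta+mu\Delta^{270})$$
that returns any entry of $XY$ in time $\tilde O(u/\Delta^{10}+\Delta^{30})$.

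**Proof.**

**The base identity.** There are seven left variables: the *outer* variables $x_1,x_2,x_3$ and the *inner* variables $p_{ab}$ for $a,b\in[2]$. Likewise, the right variables are the outer $y_1,y_2,y_3$ and the inner $q_{ab}$.

Extend $p$ to a $3\times3$ array whose third column is zero and whose columns each sum to zero. Extend $q$ to a $3\times3$ array whose third row is zero and whose rows each sum to zero.

For the ten symbols of $\Sigma=\{0\}\cup[3]^2$, define
$$\phi_{ab}=x_a+p_{ab},\qquad \psi_{ab}=y_b+q_{ab},\qquad
\phi_0=-\sum_a x_a,\qquad \psi_0=\sum_b y_b .$$
The zero sums cancel the mixed terms, and $\phi_0\psi_0$ cancels the outer terms. Thus
$$\sum_{\sigma\in\Sigma}\phi_\sigma\psi_\sigma=\sum_{a,b\in[2]}p_{ab}q_{ab}. \tag{2}$$

**The tensor power.** Put $k=9d$, $L=19k$ and $D=4^k=\Delta^{18}$.

Let $A$ be an integer array indexed by the strings of $L$ left variables that contain exactly $k$ inner variables. Define $B$ in the same way on the right.

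Fix a $k$-element set $Q\subseteq[L]$. The entries of $A$ whose inner positions are $Q$ form a $3^{L-k}\times D$ matrix $A_Q$. Its rows are indexed by the outer letters and its columns by the inner letters. Similarly, $B$ gives a $D\times3^{L-k}$ matrix $B_Q$.

For $\pi\in\Sigma^L$, define
$$\Phi_\pi(A)=\sum_v A_v\prod_{l=1}^L[v_l]\phi_{\pi_l},\qquad
\Psi_\pi(B)=\sum_w B_w\prod_{l=1}^L[w_l]\psi_{\pi_l},$$
where $[z]\phi$ is the coefficient of the variable $z$ in $\phi$.

For $\alpha,\beta\in[3]^{[L]\setminus Q}$, let $\Pi(Q,\alpha,\beta)$ be the set of $10^k$ strings $\pi$ with $\pi_l=(\alpha_l,\beta_l)$ for all $l\notin Q$. We claim that
$$(A_QB_Q)_{\alpha\beta}=\sum_{\pi\in\Pi(Q,\alpha,\beta)}\Phi_\pi(A)\Psi_\pi(B). \tag{3}$$

The coefficient of $A_vB_w$ on the right is a product over positions. By (2), the factor at $l\in Q$ is $1$ if $(v_l,w_l)=(p_{ab},q_{ab})$ for some $a,b$, and is $0$ otherwise.

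A nonzero coefficient therefore uses up all $k$ inner letters of both strings. At each $l\notin Q$, both letters are then outer. The factor there is $1$ if they are $x_{\alpha_l}$ and $y_{\beta_l}$, and is $0$ otherwise. This proves (3).

**One tile.** Put $K=\lfloor\binom Lk^{1/2}\rfloor$ and $g=K3^{L-k}$. Split a $g\times D$ matrix into $K$ row blocks, and a $D\times g$ matrix into $K$ column blocks.

Assign a distinct set $Q$ to each of the $K^2$ pairs of blocks, in a fixed way. Use the two blocks as $A_Q$ and $B_Q$, and set all unused entries to zero.

Now $A$ depends only on the left matrix, and $B$ depends only on the right matrix. Each entry of their product has the form (3), where the set $\Pi$ depends only on the position of the entry.

**Counting terms.** Say that $\pi$ has *order* $r$ if it has exactly $k-r$ zeros. Only the orders $0\le r\le k$ occur in (3). The number of strings of order $r$ is
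$$n_r=\binom{L}{k-r}9^{L-k+r}.$$
We have $g^2\le n_0\le4g^2$ and
$$\frac{n_{r+1}}{n_r}=\frac{9(k-r)}{L-k+r+1}\le\frac12 .$$
Hence
$$\sum_{r\ge0}n_r\le8g^2,\qquad \sum_{r\ge d}n_r\le8g^2/\Delta. \tag{4}$$
Since $\binom{19k}{k}\le64^k$ and $9^{18}\le2^{58}$, we also have $g\le2^{32k}=\Delta^{288}$.

Within one set $\Pi$, the number of strings of order less than $d$ is
$$\sum_{r<d}\binom kr9^r\le72^d\sum_r\binom kr8^{-r}
=\bigl(72\,(9/8)^9\bigr)^d\le\Delta^8. \tag{5}$$

**The data structure.** Pad with zeros so that $g$ divides $m$ and $D$ divides $u$. This at most doubles each dimension.

Split $X$ into $g\times D$ tiles $X_{I,z}$, and split $Y$ into $D\times g$ tiles $Y_{z,J}$. Let $A_{I,z}$ and $B_{z,J}$ be the corresponding arrays. We store:

1. $\Phi_\pi(A_{I,z})$ and $\Psi_\pi(B_{z,J})$, for all tiles and all $\pi$ of order $0\le r<d$;
2. the sum $\sum_z\Phi_\pi(A_{I,z})\Psi_\pi(B_{z,J})$, for all $I,J$ and all $\pi$ of order at least $d$.

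By (4), the first part has size $O((m/g)(u/D)g^2)=O(mu\Delta^{270})$, and the second has size $O(m^2/\Delta)$. Since $L=O(\log N)$, every string and every stored number fits in $O(1)$ words.

To compute an entry of $XY$, sum (3) over $z$. The terms of order at least $d$ need at most $10^k\le\Delta^{30}$ lookups in the second part. By (5), the other terms need at most $(u/D)\Delta^8=u/\Delta^{10}$ products of numbers from the first part. ∎

**Corollary 6.** Under the same conditions on $m,u,\Delta$, consider $m$ subsets of $[u]$. One can return a common element of two given sets, or report that there is none, within the bounds of Lemma 5 up to logarithmic factors.

**Proof.** We use the standard isolation argument for witnesses [Sei95]. For each rate $1,1/2,\dots,2^{-\lceil\log_2u\rceil}$, sample $O(\log N)$ subsets of $[u]$ at that rate. With high probability, every nonempty pairwise intersection meets some sample in exactly one element.

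For each sample $U$, apply Lemma 5 to
$$X_{ix}=x\cdot\mathbf 1[x\in S_i\cap U],\qquad Y_{xj}=\mathbf 1[x\in S_j].$$
Entry $(i,j)$ of the product is the sum of the elements of $S_i\cap S_j\cap U$. The query tests each of these $O(\log^2N)$ numbers for membership in both sets. ∎

## 4. Set disjointness

### Proof of Theorem 1

Let $H=\min\{T,N/T^2\}$, and let $\Delta$ be the largest power of two that is at most $H^{1/280}$. If $\Delta=1$, the classical structure suffices. Otherwise put
$$m=\lceil N/T\rceil,\qquad s=T\Delta,\qquad G=\Delta^7 .$$
Then $m\ge T\ge\Delta^{280}$. We show that space $\tilde O(m^2/\Delta)$ suffices.

**Small and large sets.** Store every set in sorted order. If a query set has at most $T$ elements, scan it.

At most $m$ sets have more than $T$ elements, and at most $m/\Delta$ have more than $s$. Tabulate an answer for each pair consisting of a set of size above $s$ and a set of size above $T$. This takes $O(m^2/\Delta)$ words.

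The remaining queries concern sets $S_1,\dots,S_m$ of size at most $s$, where we pad with empty sets if necessary. Call an element *rare* if it lies in at most $m/\Delta^8$ of these sets, and *frequent* otherwise. We search for the two kinds of common element separately.

**Rare elements.** Split $[m]$ into blocks of $G$ consecutive indices, padding the last block. For each $i$ and each block $J$, define an auction:

- The bidders are the rare elements of $S_i$, padded to $s$ bidders.
- The items are the indices in $J$.
- An element $x$ bids the value $0$ on $j$ exactly when $x\in S_j$.

A winning bid on $j$ gives a rare element of $S_i\cap S_j$. If there is no bid, there is no such element.

For each element, store the sorted list of indices of the sets containing it. These lists take $O(N)$ words. Binary search in them makes every auction accessible.

For fixed $i$, all the auctions together have at most $sm/\Delta^8$ bids. So at most $m/\Delta^8$ of them are not sparse. We store the $G$ answers of each such auction explicitly. Over all $i$, this takes $O(m^2/\Delta)$ words.

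Apply Lemma 4 to the sparse auctions. The query time is $\tilde O(s/\Delta)=\tilde O(T)$, and the space is
$$\tilde O\bigl(m\lceil m/G\rceil\, G/\Delta+sG\bigr)=\tilde O(m^2/\Delta+sG).$$

**Frequent elements.** There are at most $ms/(m/\Delta^8)=s\Delta^8$ frequent elements. Apply Corollary 6 with $u=s\Delta^8$. The query time is
$$\tilde O(s/\Delta^2+\Delta^{30})\le\tilde O(T).$$
Since $ms\le2N\Delta$, the space is $\tilde O(m^2/\Delta+N\Delta^{279})$.

Finally, $\Delta^{280}\le N/T^2$ gives $N\Delta^{279}\le m^2/\Delta$. This also absorbs the terms $O(N)$ and $\tilde O(sG)$. ∎

### Proof of Theorem 3

Assume $N$ is large. Use the same construction with
$$\Delta=\lfloor N^{2\gamma/15}\rfloor,\qquad T=\lfloor\sqrt{N/\Delta}\rfloor .$$
Then $m/\Delta^8\ge\sqrt N/\Delta^{15/2}\ge N^{1/2-\gamma}$. So every element is rare, and Corollary 6 is not needed.

Lemma 4 applies because $G^2\le N^{7/15}\le s$. The space is $\tilde O(N+m^2/\Delta+sG)=\tilde O(N)$. The query time is $\tilde O(T)=\tilde O(N^{1/2-\gamma/15})$. ∎

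## 5. Range mode

We now prove Theorem 2. The pivots used below come from work on bounded-difference min-plus products [BGSV16, VX20].

Let $H=\min\{T,n/T^2\}$ and $\Delta=\lfloor H^{1/18000}\rfloor$. If $\Delta=1$, use the structure of [KMS05]. Otherwise put
$$m=\lceil n/T\rceil,\qquad s=T\Delta,\qquad G=\Delta^7 .$$
We again aim for space $\tilde O(m^2/\Delta)$.

Store the sorted list of positions of each value. We can then count any value in any interval in time $O(\log n)$. Let $P_c(i)$ be the number of occurrences of $c$ among the first $\min(iT,n)$ entries, and put
$$F_c(i,j)=P_c(j)-P_c(i).$$
We use this definition for $i>j$ as well.

A query interval consists of a possibly empty span between two boundaries $i\le j$, together with fewer than $2T$ other entries. Take any one mode of the span. Either it or one of the other entries is a mode of the whole interval [KMS05].

It therefore suffices, given $0\le i<j\le m$, to list in time $\tilde O(T)$ some values that include a maximizer of $F_c(i,j)$.

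### Values with few occurrences

Consider the values that occur at most $m/\Delta$ times in the array. For fixed $i$, the maximum of $F_c(i,j)$ over these values is nondecreasing in $j\ge i$. It increases at most $m/\Delta$ times.

Store each point of increase together with a maximizing value. The value stored at the last increase up to $j$ is still a maximizer at $j$. This takes $O(m^2/\Delta)$ words in total.

### The other values

At most $n\Delta/m\le s$ values remain, and we may assume there is at least one. From now on, $c$ ranges over these values. Let
$$V(i,j)=\max_cF_c(i,j),$$
which is nondecreasing in $j$.

Split the boundary indices into $b=\lceil(m+1)/G\rceil$ blocks of $G$ consecutive indices. Name each block by its first index $j_0$. Store $V(i,j_0)$ for all $i$ and all blocks, using $O(m^2/G)$ words.

We use three definitions:

- $c$ is *steep* in block $j_0$ if $F_c(j_0,j_0+G-1)>G$.
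- $c$ is *close* for $(i,j_0)$ if $F_c(i,j_0)\ge V(i,j_0)-G$.
- $c$ is *popular* for $i$ if it is close for $(i,j_0)$ for more than $b/(G\Delta)$ blocks $j_0$.

A block spans at most $GT$ entries, so it has at most $T$ steep values. Store them for every block, using $O(n)$ words in total. Also store whether each value is popular for each $i$, using $O(ms)=O(n\Delta)$ words.

Fix a query $(i,j)$ with $j$ in block $j_0$, and let $c^*$ attain $V(i,j)$. The query lists all steep values of this block, so we may assume that $c^*$ is not steep. Then
$$V(i,j_0)\le V(i,j)\le F_{c^*}(i,j_0)+G\le V(i,j_0)+G. \tag{6}$$
In particular, $c^*$ is close for $(i,j_0)$. The query runs the procedures for both of the following cases.

**Case 1: $c^*$ is not popular for $i$.** Define an auction for each pair $(i,j_0)$. Its bidders are the values, padded to $s$, and its items are the indices in the block.

A value $c$ bids exactly when it is close for $(i,j_0)$ and not popular for $i$. It then bids $F_c(i,j')$ on every index $j'$ in the block. These auctions are accessible. Since $c^*$ bids, the winner on $j$ attains $V(i,j)$.

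For fixed $i$, the total number of bids is at most
$$s\cdot\frac{b}{G\Delta}\cdot G=\frac{sb}{\Delta}.$$
So at most $b/\Delta$ of these auctions are not sparse. Store their answers explicitly, and apply Lemma 4 to the rest. The space is $\tilde O(m^2/\Delta+sG)$, and the query time is $\tilde O(T)$.

**Case 2: $c^*$ is popular for $i$.** During preprocessing, choose a random set $\mathcal P$ of $O(G\Delta\log n)$ *pivot* blocks. With high probability, for every index $i'$ and every value popular for $i'$, that value is close for $(i',p)$ for some $p\in\mathcal P$.

For each index $i'$, pivot $p$ and integer $v$, define
$$Z(i',p,v)=\{c:F_c(i',p)=v\}.$$
For fixed $i'$ and $p$, these sets partition the values. The nonempty ones therefore have total size at most
$$N:=(m+1)\,|\mathcal P|\,s=\tilde O(n\Delta^9),$$
and $N\ge n$. Store them using Theorem 1 with time parameter $T'=\lceil T/\Delta^{22}\rceil$, together with a dictionary of their names.

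Let $p$ be a pivot such that $c^*$ is close for $(i,p)$, and put $v=F_{c^*}(i,p)$. Since $F_c(i,j)=F_c(i,p)-F_c(j,p)$, the intersection
$$Z(i,p,v)\;\cap\;Z\bigl(j,p,\,v-V(i,j)\bigr)$$
contains $c^*$, and each of its elements attains $V(i,j)$.

The query does not know $p$, $v$ or $V(i,j)$, so it tries all possibilities:

- $|\mathcal P|$ choices of $p$;
- $G+1$ choices of $v\in[V(i,p)-G,\,V(i,p)]$;
- $G+1$ choices of $V(i,j)$, by (6).

This makes $\tilde O(G^3\Delta)=\tilde O(\Delta^{22})$ disjointness queries, which take total time $\tilde O(T)$. The query lists every element they return.

For the space, note that $T'\le T\le\sqrt N$ and
$$\min\{T',N/T'^2\}\ge H/\Delta^{22}\ge\Delta^{63\cdot280}.$$
Theorem 1 therefore gives space
$$\tilde O\!\left(\frac{n^2\Delta^{18}}{T^2/\Delta^{44}}\cdot\Delta^{-63}\right)=\tilde O(m^2/\Delta).$$

The remaining space terms, $O(n\Delta)$ and $\tilde O(sG)$, are also $\tilde O(m^2/\Delta)$, because $\Delta^2\le n/T^2$ and $sG\le n$. This proves Theorem 2. ∎

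## 6. What remains open

The theorems do not settle the two endpoints of the tradeoff.

With polylogarithmic query time they give no polynomial saving, so the conjecture that constant query time needs nearly quadratic space is unaffected.

With space $\tilde O(N)$, query time $N^{1/2-\Omega(1)}$ remains open for unrestricted families, and likewise for range mode. For set disjointness, Theorem 3 shows that the only remaining obstacle is the elements that lie in at least $N^{1/2-o(1)}$ sets.
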